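\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\title{The largest eigenvalue of arbitrary deterministic\\ deformations of large Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

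\begin{abstract}
We determine when the fluctuations of the largest eigenvalue of $A+W$ are universal, where $W$ is a real or complex Wigner matrix and $A$ is any deterministic matrix. Nothing is assumed on the rank, the norm or the spectral edge of $A$. Among i.i.d.\ entries with a finite fourth moment, universality holds if and only if an explicit delocalization parameter of $A$ tends to zero. The universal limits form a compact family containing the Tracy--Widom and Baik--Ben Arous--P\'ech\'e laws. For the rank one model of F\'eral and P\'ech\'e, the three regimes of the phase transition hold if and only if $s^4\,\Prob(|\xi|>s)\to0$. The proof is an interpolation with a cutoff that controls its own derivatives, and it needs no local law for $W$.
\end{abstract}

\section{Introduction: model and results}

Let $A=A_N$ be a deterministic $N\times N$ matrix, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). We study the largest eigenvalues of $A+W$, where $W=N^{-1/2}(\xi_{ij})$ is a Wigner matrix of the same symmetry. The laws of the entries may depend on $N,i,j$. We assume that
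\begin{itemize}
\item[(i)] the variables $\xi_{ii}$, $\re\xi_{ij}$, $\im\xi_{ij}$ ($i<j$) are independent and centered;
\item[(ii)] for $i<j$, $\E\xi_{ij}^2=1$ if $\beta=1$, and $\E(\re\xi_{ij})^2=\E(\im\xi_{ij})^2=1/2$ if $\beta=2$;
\item[(iii)] $\sup_{N,\,i<j}s^4\,\Prob(|\xi_{ij}|>s)\to0$ as $s\to\infty$;
\item[(iv)] the variables $\xi_{ii}^2$ are uniformly integrable.
\end{itemize}
The entries are called i.i.d.\ if those above the diagonal share one law, those on the diagonal share another, and neither law depends on $N$. We write $\Gamma$ for a GOE or GUE matrix independent of $W$, with variance $1/N$ off the diagonal and $2/(\beta N)$ on it. The eigenvalues of a matrix $M$ are $\lambda_1(M)\ge\lambda_2(M)\ge\cdots$.

For a rank one deformation of the GUE with eigenvalue $\theta$, P\'ech\'e \cite{Pe} found the transition discovered in \cite{BBP} for covariance matrices. The fluctuations of $\lambda_1$ are Tracy--Widom for $\theta<1$, deformed Tracy--Widom for $\theta=1$ and Gaussian for $\theta>1$. For $A_{ij}=\theta/N$ and symmetric sub-Gaussian entries, F\'eral and P\'ech\'e \cite{FP} proved that the three regimes persist in the complex case, and the first one in the real case. Later work went in three directions.

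\emph{Bounded rank.} The critical Gaussian limits for both symmetries are due to Bloemendal and Vir\'ag \cite{BV}. Outliers are not universal when the eigenvectors of $A$ are localized \cite{CDF}, and third moments shift them \cite{RS,KY2}. Knowles and Yin \cite{KY1,KY2} treated subexponential entries outside the critical window. Liu and Zou \cite{LZ} proved universality inside the window for symmetric sub-Gaussian entries, also with variance profiles.

\emph{Few moments.} For $A=0$, Lee and Yin \cite{LY} showed that (iii) is necessary and sufficient for the Tracy--Widom limit. For bounded rank, first order limits under finite moment assumptions are obtained in \cite{GHLZ}.

\emph{Large rank.} Tracy--Widom limits are known for GUE noise \cite{Pe,Sh,CP,NV}. For Wigner noise they are known at a regular edge, with all moments finite \cite{LS,KY3,AEKS}. The edge of Dyson's Brownian motion is studied in \cite{LaY,AH,HXX}.

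We treat all deformations at once. Write $\av X=N^{-1}\Tr X$. Let $\omega>\lambda_1(A)$ be the unique solution of $\av{(\omega-A)^{-2}}=1$, and put
\begin{equation}\label{def}
R=(\omega-A)^{-1},\qquad E_A=\omega+\av R,\qquad \rho=(\Tr R^3)^{1/3},\qquad \eta=\eta_A=\rho/N .
\end{equation}
The number $E_A$ is the right edge of the free convolution of the spectral measure of $A$ with the semicircle law \cite{Bi}. The scale of the fluctuations will be $\eta$. The eigenvalues of $A$ enter through $\alpha(A)$ and its eigenvectors through $\delta$, where
\[
\alpha(A)=\Big(\frac{\lambda_1(R)}\rho,\dots,\frac{\lambda_N(R)}\rho,0,\dots\Big),\qquad
\delta=\frac1{\sqrt N}\Big(\sum_i|Re_i|^3\Big)^{1/3}.
\]
Since $\sum_i|Re_i|^2=\Tr R^2=N$, the inequalities of Jensen and H\"older give
\begin{equation}\label{basic}
N^{-2/3}\le\eta\le N^{-1/2},\qquad \delta^3\le\max_i\frac{|Re_i|}{\sqrt N}\le\delta\le\sqrt N\eta\le\alpha_1(A)^{1/2}.
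\end{equation}
Thus $\delta\to0$ means that the probability vector $(|Re_i|^2/N)_i$ is delocalized. Finally set
\begin{equation}\label{Sigma}
\Sigma_{ij}=1_{i\ne j}\,N^{-3/2}\,\E\big[\xi_{ij}|\xi_{ij}|^2\big]R_{ii}R_{jj},\qquad
m_N=1+\max_{i<j}\E\min(|\xi_{ij}|^4,N^2).
\end{equation}
The matrix $\Sigma$ vanishes for symmetric laws. The sequence $m_N$ is bounded when the fourth moments are, and (iii) always gives $m_N=o(\log N)$.

\begin{theo}\label{main}
Assume (i)--(iv) and $m_N\delta\to0$. Then $(\lambda_1(A+W)-E_A)/\eta$ is tight, its limit laws have no atoms, and
\begin{equation}\label{univ}
\sup_{t\in\mathbb R}\big|\Prob(\lambda_1(A+W)\le t)-\Prob(\lambda_1(A+\Sigma+\Gamma)\le t)\big|\to0 .
\end{equation}
For fixed $k$ and $L$, the same holds for the joint distribution function of $\lambda_1,\dots,\lambda_k$, uniformly over $t_1,\dots,t_k\ge E_A-L\eta$. If moreover $\sqrt N\eta\to0$, then $\Sigma$ can be omitted.
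\end{theo}

Next we list the Gaussian limits. Give the set $\Delta=\{\alpha_1\ge\alpha_2\ge\dots\ge0:\sum_j\alpha_j^3\le1\}$ the supremum distance. It is compact, because $\alpha_j\le j^{-1/3}$.

\begin{theo}\label{class}
For each $\beta$ there is a family $(\mu_\alpha)_{\alpha\in\Delta}$ of atomless probability laws, continuous in $\alpha$ for the Kolmogorov distance, such that $(\lambda_1(A+\Gamma)-E_A)/\eta_A$ has law $\mu_{\alpha(A)}$ for every $N$ and every $A$. The vectors $\alpha(A)$ are dense in $\Delta$, and $\mu_0$ is the Tracy--Widom law $TW_\beta$ of \cite{TW}.
\end{theo}

Applied to $A+\Sigma$, this identifies all the limits in Theorem \ref{main}. For $\beta=2$, edge processes with infinitely many summable parameters were constructed by determinantal methods in \cite{BP,Di}.

\begin{coro}\label{tw}
Assume (i)--(iv), $m_N\delta\to0$ and $\alpha_1(A)\to0$. Then $(\lambda_1(A+W)-E_A)/\eta$ converges in law to $TW_\beta$. For fixed $k$, the $k$ largest eigenvalues, rescaled in this way, have the same joint limit as those of $\Gamma$.
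\end{coro}

For i.i.d.\ entries with a finite fourth moment, the only hypothesis left is $\alpha_1(A)\to0$, by \eqref{basic}. It holds whenever $\omega-\lambda_1(A)\gg N^{-1/3}$, whereas the regular edges of \cite{LS,KY3} have $\omega-\lambda_1(A)\ge c$. It also holds whenever the multiplicity of $\lambda_1(A)$ tends to infinity, however slowly.

The next statement contains the main theorem of \cite{FP}. It covers real entries, and it needs neither symmetric laws nor a finite fourth moment.

\begin{coro}\label{bbp}
Assume only (i)--(iv).
\begin{itemize}
\item[(a)] Let $r$ be fixed, and let $A$ have arbitrary eigenvectors and eigenvalues $\theta_1,\dots,\theta_r,0,\dots,0$, with $N^{1/3}(1-\theta_j)\to w_j\in(-\infty,\infty]$. Then the variables $N^{2/3}(\lambda_k(A+W)-2)$, $k\ge1$, converge jointly to the Bloemendal--Vir\'ag limit with parameters $w_1,\dots,w_r$.
\item[(b)] Let $A_{ij}=\theta/N$ with $\theta>1$ fixed, and $\kappa_N=N^{-2}\sum_{i\ne j}\E[\xi_{ij}|\xi_{ij}|^2]$. Then
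\[
\sqrt N\Big(\lambda_1(A+W)-\theta-\frac1\theta\Big)-\kappa_N\frac{\theta^2-1}{\theta^4}\ \Longrightarrow\ \mathcal N\Big(0,\frac2\beta\,\frac{\theta^2-1}{\theta^2}\Big).
\]
\end{itemize}
\end{coro}

The hypotheses cannot be dropped. Part (b) below is the necessity argument of \cite{LY}, and part (a) extends an observation of \cite{CDF} to all deformations.

\begin{theo}\label{nec}
(a) If $\delta\not\to0$, then \eqref{univ} fails when $W$ is a GOE or GUE matrix whose diagonal is multiplied by a large enough constant.

Now let the entries be i.i.d.\ and satisfy (i), (ii), (iv).

(b) If (iii) fails, then $(\lambda_1(A+W)-E_A)/\eta$ is not tight, for any bounded sequence $A$.

(c) If $\E|\xi_{12}|^4=\infty$, then it is not tight for some bounded sequence $A$ with $\alpha_1(A)\to0$.
\end{theo}

So for i.i.d.\ entries, (iii) is necessary and sufficient in Corollary \ref{bbp}. A finite fourth moment is necessary and sufficient for the Tracy--Widom limit to hold along all sequences with $\alpha_1(A)\to0$.

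When $\delta\not\to0$, only a few rows are responsible for the failure of universality. For a set $J$ of indices, let $W^J$ be the matrix $W$ with its $J\times J$ block replaced by that of $\Sigma+\Gamma$.

\begin{theo}\label{loc}
Assume (i)--(iv) and $\sup_Nm_N<\infty$, and let $A$ be arbitrary. Let $J$ be the set of all indices except those of the $k_N$ largest values of $|Re_i|$, where $k_N\to\infty$ arbitrarily slowly. Then $(\lambda_1(A+W)-E_A)/\eta$ is tight, and the L\'evy distance between its law and that of $(\lambda_1(A+W^J)-E_A)/\eta$ tends to zero.
\end{theo}

\begin{remark}
Three questions are left open. We do not prove that the laws $\mu_\alpha$ are distinct. We give no formula for the non-universal limits of Theorem \ref{loc}; for bounded rank see \cite{CDF,RS,KY2}. When the fourth moment is infinite, Theorem \ref{nec}(c) shows that $\delta\to0$ is not enough, but we do not claim that $m_N\delta\to0$ is the exact threshold.
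\end{remark}

Our Gaussian estimates follow the resolvent along a random characteristic of the matrix Brownian motion, a method used in \cite{HL,SW,AH}. The passage from $\Gamma$ to $W$ is a Green function comparison in the spirit of \cite{EYY}, carried out with the cumulant expansion of \cite{KKP}. The new point is that the bounds on the resolvent are put inside the test function, as a cutoff whose derivatives are controlled by the same bounds. No power of $N$ is lost, which is why $\delta$ may decay arbitrarily slowly. For Theorem \ref{class} we move $A$ along a path and cancel the leading terms by loop equations, an idea that goes back to \cite{LS}.

Section \ref{core} derives Theorems \ref{main} and \ref{class} from four propositions, which are proved in Sections \ref{gauss}--\ref{param}. Section \ref{finite} treats bounded rank, and Section \ref{fail} proves Theorems \ref{nec} and \ref{loc}.

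We write $\|X\|$ for the operator norm, $\|X\|_p$ for Schatten norms, $|u|_p$ for $\ell^p$ norms of vectors, and $|u|=|u|_2$. Constants $c,C$ may change from line to line and never depend on $N$. We put $\iota=2/\beta-1$.

\section{Core of the proof}\label{core}

For a Hermitian matrix $M$, let $G(\zeta)=(\zeta-M)^{-1}$. For $\zeta\notin\mathbb R$ and $z$ outside the spectrum, the resolvent identity gives
\begin{gather}
|\im v^*G(\zeta)v|=|\im\zeta|\,|G(\zeta)v|^2,\label{ward}\\
|v^*(G(\zeta)-G(z))w|\le\Big(|z-\zeta|+\frac{|z-\zeta|^2}{|\im\zeta|}\Big)|G(z)v|\,|G(z)w| .\label{shift}
\end{gather}
For $x\ge0$ put $R_x=(\omega+x-A)^{-1}$ and $E_x=\omega+x+\av{R_x}$. Then
\begin{equation}\label{Ex}
R-R_x=xRR_x,\qquad E_x-E_A=x^2\av{R^2R_x}\le(x\rho)^2\eta .
\end{equation}

The first two propositions concern $M=A+B+\Gamma$, where $B$ is deterministic, has the symmetry of $A$, and satisfies $\|B\|_2\le bN^{-1/2}$. By (iii), $\|\Sigma\|_2\le CN^{-3/2}\sum_iR_{ii}^2\le CN^{-1/2}$, so $B=\Sigma$ is allowed.

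\begin{prop}\label{P1}
Let $z=E_A+\ii\eta$ and $p\ge1$. There is $C=C(p,b)$ such that, for all vectors $v,w$,
\[
\|\lambda_1(M)-E_A\|_{L^p}\le C\eta,\qquad \|v^*(G(z)-R)w\|_{L^p}\le C\,|Rv|\,|Rw|/\rho .
\]
In particular $\|\Tr(G(z)-R)\|_{L^p}\le C/\eta$.
\end{prop}

\begin{prop}\label{P2}
For all $k,L\ge1$ and every interval $I\subset[E_A-L\eta,\infty)$,
\[
\Prob(\lambda_k(M)\in I)\le C(b)/L+C(L)\,|I|/\eta .
\]
\end{prop}

To state the comparison, fix $x\ge0$ and a set $J$ of indices. Only $x=0$ and $J=\{1,\dots,N\}$ are needed before Section \ref{fail}. Form $\Sigma$ and $W^J$ with $R_x$ in place of $R$, and put
\[
z=E_x+\ii\eta,\qquad \sigma_i=\max(1,|R_xe_i|),\qquad \delta_J=N^{-1/2}\Big(\sum_{i\in J}\sigma_i^3\Big)^{1/3}.
\]
Then $\sum_i\sigma_i^2\le2N$ and $\sum_i\sigma_i^3\le2N^{3/2}\delta^3\le2\rho^3$. For any Hermitian $M$, write $G=G(z)$ and
\[
T_{ab}=\frac{(G-R_x)_{ab}}{\sqrt{\sigma_a\sigma_b}},\qquad \Phi_0=\eta^2\Tr G^*G,\qquad \Phi_1=\sum_a|T_{aa}|^4,\qquad \Phi_2=\sum_{a,b}|T_{ab}|^8,
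\]
and $\Phi=\Phi_0+\Phi_1+\Phi_2$. Let $X=(X_1,\dots,X_m)$ with $X_l=\Tr\varphi_l((M-E_x)/\eta)$, where each $\varphi_l$ is smooth and real, with compactly supported derivative. Below, $f$ always denotes a smooth function which is bounded together with each of its derivatives.

\begin{prop}\label{P3}
Let $F(M)=f(X,\Phi_0,\Phi_1,\Phi_2)$, where $f$ vanishes for $\Phi>L$. If $\delta_J\le1$, then
\[
|\E F(A+W)-\E F(A+W^J)|\le C\big(m_N\delta_J+\epsilon(\delta_J)\big).
\]
Here $\epsilon(d)\to0$ as $d\to0$. The function $\epsilon$ depends only on the bounds in (iii)--(iv), and $C$ only on these bounds and on $f$, $L$ and the $\varphi_l$.
\end{prop}

Let $\cQ_k$ be the space of rational functions that have no poles other than $\pm\ii$ and are $O(|\lambda|^{-k})$ at infinity.

\begin{prop}\label{P4}
Let $p_1,\dots,p_m\in\cQ_3$ be real. The expectation of $f(\Tr p_1(\cM),\dots,\Tr p_m(\cM))$, where $\cM=(A+\Gamma-E_A)/\eta_A$, is a Lipschitz function of $\alpha(A)\in\Delta$. The constant depends only on $f$ and the $p_l$, and matrices of different sizes may be compared.
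\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: removing the cutoff.} Take $x=0$ and $J=\{1,\dots,N\}$, so that $W^J=\Sigma+\Gamma$ and $\delta_J\le2\delta$. For $M=A+\Sigma+\Gamma$, Proposition \ref{P1} gives $\|T_{ab}\|_{L^8}\le C\sqrt{\sigma_a\sigma_b}/\rho$. Since $\sum_a\sigma_a^4\le C\rho^4$ and $\Phi_0=-\eta\im\Tr(G-R)$, we get $\E\Phi\le C$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Proposition \ref{P3} applied to $\chi(\Phi/L)$ shows that $\Phi(A+W)$ is tight. Apply it next to $f(X)\chi(\Phi/L)$, and let $N\to\infty$ and then $L\to\infty$. This gives
\begin{equation}\label{smooth}
\E f(X(A+W))-\E f(X(A+\Sigma+\Gamma))\to0 .
\end{equation}

\emph{Step 2: distribution functions.} Let $\varphi$ increase from $0$ to $1$ on $[t,t+\epsilon]$, and let $\chi_k$ decrease from $1$ to $0$ on $[k-1,k]$. For every Hermitian $\cM$,
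\begin{equation}\label{sand}
1_{\lambda_k(\cM)\le t}\le\chi_k(\Tr\varphi(\cM))\le1_{\lambda_k(\cM)\le t+\epsilon}.
\end{equation}
By Proposition \ref{P2}, the rescaled Gaussian distribution functions are equicontinuous on every half-line $[-L,\infty)$. By Proposition \ref{P1}, the rescaled Gaussian $\lambda_1$ is tight. Apply \eqref{smooth} to products of the functions \eqref{sand}, with $t$ in a fine finite grid, and use monotonicity between grid points. This proves all the claims but the last.

\emph{Step 3: removing $\Sigma$.} Let $F=f(X)$ and $M=A+t\Sigma+\Gamma$ with $0\le t\le1$. Define the gradient by $dF=\Tr(\nabla F\,dM)$. It satisfies $\pm\nabla F\le C\eta\,G^*G$. Let $(v_j)$ be an orthonormal eigenbasis of $A+t\Sigma$. The law of $M$ is invariant under conjugation by the reflections $1-2v_jv_j^*$, so $\E\nabla F$ is diagonal in this basis. By \eqref{ward} and Proposition \ref{P1}, its entries are at most $C|Rv_j|^2/\rho$ in modulus. Hence $\|\E\nabla F\|_2\le C\|R^2\|_2/\rho\le C\rho$, and
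\[
\Big|\frac d{dt}\E F\Big|\le\|\Sigma\|_2\,\|\E\nabla F\|_2\le C\sqrt N\eta .
\]
If $\sqrt N\eta\to0$, then \eqref{smooth} holds without $\Sigma$, and Step 2 applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class} and Corollary \ref{tw}]
Let $\cM=(A+\Gamma-E_A)/\eta_A$. Given $\varphi\in C_c(\mathbb R)$ and $\epsilon>0$, the Stone--Weierstrass theorem provides a real $p\in\cQ_3$ with $|\varphi-p|\le\epsilon/(1+\lambda^2)$. Then $\E|\Tr\varphi(\cM)-\Tr p(\cM)|\le\epsilon\,\E\Phi_0\le C\epsilon$. Functions $\varphi$ that are constant near $+\infty$ can be truncated, since $\Prob(\lambda_1(\cM)>L)\le C/L$.

So by Proposition \ref{P4}, the expectation of any product of the functions \eqref{sand} is uniformly continuous in $\alpha(A)$. As in Step 2, the same follows for the joint distribution function of the $k$ largest eigenvalues at a fixed point, and for the law of $\lambda_1(\cM)$ in the Kolmogorov distance.

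Every finitely supported $\alpha\in\Delta$ with $\sum\alpha_j^3=1$ is of the form $\alpha(A)$; see Section \ref{param}. These vectors are dense: truncate a given $\alpha$ and append many small equal terms. The family of laws therefore extends continuously to $\Delta$. Propositions \ref{P1} and \ref{P2} show that the extension consists of atomless probability laws.

For $A=0$ we have $E_A=2$, $\eta=N^{-2/3}$ and $\alpha_1=N^{-1/3}$, so $\mu_0=TW_\beta$. The corollary follows, since $\alpha_1\to0$ forces $\sqrt N\eta\to0$ by \eqref{basic}.
\end{proof}

\section{Estimates for the deformed Gaussian ensembles}\label{gauss}

This section proves Propositions \ref{P1} and \ref{P2}. Let $M=A+B+\Gamma$, and realize $\Gamma$ as the value at time $1$ of a matrix Brownian motion $(\Gamma_t)$ started at $0$.

\subsection{A barrier above the spectrum}

\begin{lemma}\label{barrier}
Let $K\ge2b+3$ and $x=K/\rho$. There is an event $\Omega=\Omega_K$ such that, for all $p\ge2$ and all $v,w$,
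\begin{gather*}
\Prob(\Omega^c)\le CK^{-p/3},\qquad \|1_\Omega(\lambda_1(M)-E_x)_+\|_{L^p}\le C\eta,\qquad \|1_\Omega(\lambda_1(M)-E_x)\|_{L^p}\le CK^5\eta,\\
\|1_\Omega\,v^*(G(E_x+\ii\eta)-R_x)w\|_{L^p}\le C\,|R_xv|\,|R_xw|/\rho .
\end{gather*}
The constant $C=C(p,b)$ does not depend on $K$.
\end{lemma}

\begin{proof}
\emph{Step 1: the initial condition.} Put
\[
G_0=(\omega+x-A-B)^{-1},\qquad \rho_0=\|G_0\|_3,\qquad \gamma=1-\av{G_0^2},\qquad \varepsilon=\frac{\rho_0^2}{N\gamma}.
\]
Since $\|B\|\le b/\rho\le x/2$, we have $R_{3x/2}\le G_0\le R_{x/2}$. For $r,y>0$,
\[
\frac{yr^3}{1+yr}\le r^2-\frac{r^2}{(1+yr)^2}\le2yr^3 .
\]
Sum this over the eigenvalues $r\le\rho$ of $R$, with $y=x/2$ and with $y=3x/2$. We obtain
\begin{equation}\label{init}
\rho^2/2\le N\gamma\le3K\rho^2,\qquad N\gamma\ge x\rho_0^3/2,\qquad \rho/(2K)\le\rho_0\le\rho .
\end{equation}
Using the first lower bound on $N\gamma$ once and the second twice gives $\varepsilon^3\le8/K^2\le1$. The identity $G_0-R_x=G_0BR_x$ and the bound $\|G_0\|\le2/x$ give
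\begin{equation}\label{init2}
|G_0v|\le2|R_xv|,\qquad |v^*(G_0-R_x)w|\le2b\,|R_xv||R_xw|/\rho,\qquad |\av{G_0-R_x}|\le b\eta .
\end{equation}
The last bound uses $|\Tr G_0BR_x|\le\|G_0\|_4\|B\|_2\|R_x\|_4$.

\emph{Step 2: the flow.} As long as $\zeta_t>\lambda_1(A+B+\Gamma_t)$, define
\[
\zeta_t=\omega+x+\int_0^t\av{G_s}ds,\qquad G_t=(\zeta_t-A-B-\Gamma_t)^{-1},\qquad u_t=\exp\Big(-\int_0^t\av{G_s^2}ds\Big).
\]
We have $d\Gamma\,G^k\,d\Gamma=(\av{G^k}+\iota G^k/N)\,dt$, so It\^o's formula gives
\begin{align*}
dG&=G\,d\Gamma\,G+\tfrac{\iota}NG^3\,dt,\\
d(uG^2)&=u(G\,d\Gamma\,G^2+G^2\,d\Gamma\,G)+\tfrac{3\iota}NuG^4\,dt,\\
d(u^3\Tr G^3)&=3u^3\Tr(G^4\,d\Gamma)+\tfrac{6\iota}Nu^3\Tr G^5\,dt .
\end{align*}
The quadratic variation of $\int\Tr(Q\,d\Gamma)$ grows at rate at most $2\|Q\|_2^2/N$.

Put $Z_t=u_t^3\Tr G_t^3/\rho_0^3$ and $a_t=u_t\av{G_t^2}=-\dot u_t$. Let $\bar u_t=1-t(1-\gamma)=1-ta_0$. Then $\bar u_t\ge\gamma=\bar u_1$, and $\int_0^t\bar u_s^{-k}ds\le C_k\bar u_t^{1-k}$ for $k>1$.

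Let $\tau$ be the first time at which $Z_t$ or $u_t/\bar u_t$ leaves $(1/2,2)$, capped at $1$. Let $\Omega$ be the event that neither leaves during $[0,1]$. Up to time $\tau$,
\begin{equation}\label{upto}
\|G_t\|\le\|G_t\|_3\le C\rho_0/\bar u_t,\qquad\text{and hence}\qquad \frac1N\int_0^\tau\|G_t\|_3^2\,dt\le C\varepsilon .
\end{equation}
In particular the flow exists up to $\tau$. From now on all processes are stopped at $\tau$.

\emph{Step 3: the probability of $\Omega$.} The drift of $Z$ and the rate of its quadratic variation are at most $C\|G_t\|_3^2/N$. The Burkholder--Davis--Gundy inequality gives $\|\sup_t|Z_t-1|\|_{L^p}\le C\sqrt\varepsilon$.

Let $S_t$ be either $a_t$ or $\rho_0\av{G_t}$. By \eqref{upto}, its drift is at most $C(\varepsilon\gamma)^2\bar u_t^{-3}$, and its quadratic variation has rate at most $C(\varepsilon\gamma)^3\bar u_t^{-4}$. Therefore
\begin{equation}\label{St}
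\|S_t-S_0\|_{L^p}\le C\Big(\frac{\varepsilon\gamma}{\bar u_t}\Big)^{3/2},\qquad \Big\|\int_0^\tau|S_t-S_0|\,dt\Big\|_{L^p}\le C\varepsilon^{3/2}\gamma .
\end{equation}
Since $u_t-\bar u_t=-\int_0^t(a_s-a_0)ds$ and $\bar u_t\ge\gamma$, we conclude that $\Prob(\Omega^c)\le C\varepsilon^{p/2}\le CK^{-p/3}$.

\emph{Step 4: the largest eigenvalue.} We have $\varepsilon^{3/2}\gamma/\rho_0=\sqrt\varepsilon\rho_0/N\le\eta$. So \eqref{St} and \eqref{init2} give
\begin{equation}\label{zeta}
\|1_\Omega(\zeta_1-E_x)\|_{L^p}\le C\eta .
\end{equation}
On $\Omega$, by \eqref{init},
\[
0<\zeta_1-\lambda_1(M)=\frac1{\|G_1\|}\le\frac{\Tr G_1^2}{\Tr G_1^3}=\frac{Na_1u_1^2}{Z_1\rho_0^3}\le Ca_1K^5\eta .
\]
As $\|a_\tau\|_{L^p}\le C$, both bounds on $\lambda_1(M)$ follow.

\emph{Step 5: the resolvent.} Let $Y_t^v=u_t|G_tv|^2$. The drift of $\log Y^v$ and the rate of its quadratic variation are at most $C\|G_t\|^2/N$. By \eqref{upto} and \eqref{init2}, $Y^v_*=\sup_tY_t^v$ satisfies $\|Y_*^v\|_{L^p}\le C|R_xv|^2$.

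Put $Y=(Y_*^vY_*^w)^{1/2}$. The quadratic variation of $v^*G_tw$ has rate at most $CY^2/(N\bar u_t^2)$, and its drift is at most $C\rho_0Y/(N\bar u_t^2)$. Since $N^{-1}\int_0^1\bar u_t^{-2}dt\le C/(N\gamma)\le C/\rho^2$, we get
\[
\|v^*(G_\tau-G_0)w\|_{L^p}\le C|R_xv||R_xw|/\rho .
\]
On $\Omega$ we also have $|G_1v||G_1w|\le2Y/\gamma\le4Y/(\rho\eta)$. Use \eqref{shift} and \eqref{zeta} to pass from the point $\zeta_1$ to $E_x+\ii\eta$, and \eqref{init2} to pass from $G_0$ to $R_x$. This gives the last bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $D$ be $(\lambda_1(M)-E_A)/\eta$ or $\rho\,v^*(G(z)-R)w/(|Rv||Rw|)$. Lemma \ref{barrier} and \eqref{ward}--\eqref{Ex} give $\|1_{\Omega_K}D\|_{L^{2p}}\le CK^5$.

Let $K$ run over the numbers $2^nK_0$ with $K_0=2b+3$. Almost surely some $\Omega_K$ occurs, so
\[
|D|\le1_{\Omega_{K_0}}|D|+\sum_K1_{\Omega_K^c}1_{\Omega_{2K}}|D| .
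\]
Since $\Prob(\Omega_K^c)$ decays faster than any power of $K$, the Cauchy--Schwarz inequality gives $\|D\|_{L^p}\le C$. The bound on the trace follows from $\sum_i|Re_i|^2/\rho=1/\eta$.
\end{proof}

\subsection{Absence of atoms}

\begin{proof}[Proof of Proposition \ref{P2}]
The ordered eigenvalues of $M$ have a density $P(\lambda)$ proportional to
\[
\prod_{i<j}(\lambda_i-\lambda_j)^\beta\;e^{-\beta N|\lambda|^2/4}\int\exp\Big(\frac{\beta N}2\Tr\big[(A+B)O\diag(\lambda)O^*\big]\Big)dO,
\]
where $dO$ is the Haar measure. The integral is a log-convex function of $\lambda$.

Let $\mathbf e$ be the vector with $l$ ones followed by zeros, and let $S_l=Nl+\sum_{i\le l<j}(\lambda_i-\lambda_j)^{-2}$. If $S_l\le\Lambda^2$ and $0\le h\le1/(2\Lambda)$, then $\lambda\pm h\mathbf e$ are ordered, and
\[
\frac{P(\lambda+h\mathbf e)P(\lambda-h\mathbf e)}{P(\lambda)^2}\ge e^{-\beta Nlh^2/2}\prod_{i\le l<j}\Big(1-\frac{h^2}{(\lambda_i-\lambda_j)^2}\Big)^\beta\ge e^{-1/4}\frac9{16}>\frac14 .
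\]
So $P(\lambda)\le P(\lambda+h\mathbf e)+P(\lambda-h\mathbf e)$. Averaging over $h$ gives $P(\lambda)\le2\Lambda\int_{\mathbb R}P(\lambda+h\mathbf e)\,dh$. By Fubini's theorem,
\begin{equation}\label{weg}
\Prob(\lambda_k\in I,\ S_l\le\Lambda^2)\le2\Lambda|I|\qquad\text{for }l\ge k .
\end{equation}

Let $z=E_A+\ii\eta$. By Proposition \ref{P1}, outside an event of probability $C/L$ we have $\lambda_1\le E_A+L\eta$ and $\sum_j\eta^2|z-\lambda_j|^{-2}\le L$. Then at most $n=L(1+(L+1)^2)$ eigenvalues lie in $[E_A-(L+1)\eta,\infty)$.

If also $\lambda_k\in I$, one of these eigenvalues, with index $l\in[k,n]$, satisfies $\lambda_l-\lambda_{l+1}\ge\eta/n$ (with $\lambda_{N+1}=-\infty$). For $i\le l<j$ it follows that $|z-\lambda_j|\le C(L)(\lambda_i-\lambda_j)$. Since $N\le\eta^{-2}$, we get $S_l\le C(L)\eta^{-2}$. It remains to sum \eqref{weg} over $l\le n$.
\end{proof}

\section{Replacing the entries}\label{compare}

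This section proves Proposition \ref{P3}. The first two subsections are deterministic. Write $d=\delta_J$ and $\hat Q_{ab}=Q_{ab}/\sqrt{\sigma_a\sigma_b}$ for any matrix $Q$, so that $\hat G=\hat R_x+T$. Put
\[
g_i=(\hat R_x)_{ii}\in(0,1],\qquad \pi_i=1_{i\in J}\,\sigma_i^2/N,\qquad q_i=\pi_i^{3/4}.
\]
We have $\sum\pi_i\le2$, $\sum\pi_i^{3/2}=d^3$ and $d\le2\sqrt N\eta$. By H\"older's inequality,
\begin{equation}\label{weights}
|\pi|_2\le d^2,\qquad |q|_{8/5}\le2d^{3/4},\qquad \sum_iq_i^2/\sigma_i\le2N^{-1/2}.
\end{equation}

\subsection{Profiles}

Call a nonnegative vector $U$ a \emph{profile} if
\begin{equation}\label{profile}
\sum_iq_iU_i\le d^{-1/2},\qquad \sum_iq_iU_i^3\le d^{3/4},\qquad \sum_i\pi_iU_i^4\le d^2 .
\end{equation}
An average of profiles is a profile. Define vectors $h_0,h_1,\dots,h_N$ by
\[
h_0(i)^2=|\im T_{ii}|=\eta|Ge_i|^2/\sigma_i,\qquad h_a(i)=|\hat G_{ai}|+|\hat G_{ia}|\quad(a\ge1).
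\]

\begin{lemma}\label{prof}
Suppose that $\Phi\le L$. Then $\sum_{a=0}^Nh_a(i)^8\le C$ for every $i$. Moreover there are positive numbers $\vartheta_0,\dots,\vartheta_N$ with $|\vartheta|_8\le C$ such that each $h_a/\vartheta_a$ is a profile.
\end{lemma}

\begin{proof}
The symmetric matrix $\mathsf K_{ab}=|(\hat R_x)_{ab}|^2$ satisfies $\sum_b\mathsf K_{ab}\sigma_b=|R_xe_a|^2/\sigma_a\le\sigma_a$. By Schur's test it is a contraction on $\ell^2$. In particular its columns have norm at most one, and the first claim follows from $\Phi_1,\Phi_2\le L$.

For $n=3,4$ consider the matrix $\mathsf H_n=(h_a(i)^n)_{a,i\ge1}$. Its entries are at most $C(\mathsf K_{ai}+|T_{ai}|^n+|T_{ia}|^n)$, and the array $(|T_{ai}|^n)$ is bounded in $\ell^{8/n}$. So $\mathsf H_3$ is bounded from $\ell^{8/5}$ to $\ell^{8/3}$, and $\mathsf H_4$ is bounded on $\ell^2$.

By \eqref{ward}, $\sum_i\sigma_ih_a(i)^2\le4h_0(a)^2/\eta$ for $a\ge1$, while $\sum_i\sigma_ih_0(i)^2=\Phi_0/\eta$. The Cauchy--Schwarz inequality, \eqref{weights} and $N^{-1/2}/\eta\le2/d$ then give
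\[
\sum_iq_ih_a(i)\le4d^{-1/2}h_0(a),\qquad \sum_iq_ih_0(i)\le Cd^{-1/2}.
\]
For $a\ge1$ we can thus take
\[
\vartheta_a=4h_0(a)+\big(d^{-3/4}(\mathsf H_3q)_a\big)^{1/3}+\big(d^{-2}(\mathsf H_4\pi)_a\big)^{1/4}.
\]
The first term is bounded in $\ell^8$ because $|h_0|_8^8\le\Phi_1$, and the other two by \eqref{weights}. Finally $\sum_iq_ih_0(i)^3\le|q|_{8/5}|h_0|_8^3$ and $\sum_i\pi_ih_0(i)^4\le|\pi|_2|h_0|_8^4$, so a constant $\vartheta_0$ works.
\end{proof}

\subsection{Derivatives of the test function}

We parametrize the $J\times J$ block by real coordinates $\nu$. An off-diagonal coordinate consists of indices $i<j$ in $J$ and a phase $\mathsf z\in\{1,\ii\}$, with only $\mathsf z=1$ if $\beta=1$. Its direction is
\[
V=V_\nu=(\mathsf ze_ie_j^*+\bar{\mathsf z}e_je_i^*)/\sqrt{\sigma_i\sigma_j}.
\]
A diagonal coordinate has $i=j\in J$ and $V=e_ie_i^*/\sigma_i$. Let $\partial=\partial_\nu$ be the derivative along $V$.

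We view $F$ as a function $\mathcal F$ of a list of real \emph{variables}. These are $\re T_{ab}$ and $\im T_{ab}$, which get the label $(a,b)$, and $X_1,\dots,X_m,\Phi_0$, which get the label $(0,0)$.

\begin{lemma}\label{var}
Suppose that $\Phi\le L$, and let $Y$ be a variable with label $(a,b)$. Put $H_a=h_a(i)+h_a(j)$ and $D_{ab}=h_a(i)h_b(j)+h_a(j)h_b(i)$. Then $|\partial Y|\le CD_{ab}$, and $|\partial^kY|\le CH_aH_b$ for $1\le k\le5$. If $i\ne j$, then
\[
|\partial^3Y-6g_ig_j\partial Y|\le C(|T_{ii}|+|T_{jj}|)D_{ab}+Ch_i(j)H_aH_b .
\]
\end{lemma}

\begin{proof}
All entries of $\hat G$ are bounded. We have $\partial^kG=k!\,G(VG)^k$. So, up to phases, $\partial^kT_{ab}/k!$ is the sum of the products
\[
\hat G_{ai_1}\hat G_{j_1i_2}\cdots\hat G_{j_{k-1}i_k}\hat G_{j_kb},\qquad \{i_l,j_l\}=\{i,j\}.
\]
This gives the first two bounds. For $k=3$, the products whose two middle factors are diagonal contribute $6\hat G_{ii}\hat G_{jj}\,\partial T_{ab}$ to $\partial^3T_{ab}$. Every other product has a middle factor bounded by $h_i(j)$. This gives the third bound.

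Next, $\Phi_0=-\im(\eta\Tr G)$, and
\begin{equation}\label{oneB}
\partial^k(\eta\Tr G)=k!\,\Tr\big(QV(GV)^{k-1}\big),\qquad |\hat Q_{ab}|\le Ch_0(a)h_0(b),
\end{equation}
with $Q=\eta G^2$. The same argument applies, with $\hat Q_{j_ki_1}$ in place of $\hat G_{ai_1}\hat G_{j_kb}$.

For $X_l$, let $\psi$ be the derivative of $\lambda\mapsto\varphi_l((\lambda-E_x)/\eta)$. The Helffer--Sj\"ostrand formula gives $\psi(\lambda)=\int(\zeta-\lambda)^{-1}\varpi(d\zeta)$. Here the complex measure $\varpi$ is supported in $|\zeta-z|\le C\eta$ and satisfies $\int(\eta/|\im\zeta|)^5\,d|\varpi|\le C$. Its total mass is zero, because $\psi$ has compact support. Thus
\[
\partial^kX_l=(k-1)!\int\Tr(G(\zeta)V)^k\,\varpi(d\zeta).
\]
Write $G(\zeta)=G+Q^\zeta$. By \eqref{shift}, $|\hat Q^\zeta_{ab}|\le C(\eta/|\im\zeta|)h_0(a)h_0(b)$.

Now expand the product. The term without $Q^\zeta$ integrates to zero. The terms with one factor $Q^\zeta$ add up to the right side of \eqref{oneB}, with $Q=\psi(M)$. The remaining terms occur only for $k\ge2$ and are at most $CH_0^2$. For $k=3$ they contain at most one entry of $\hat G$, while $i$ and $j$ each occur three times as an index. They are therefore at most $Ch_0(i)h_0(j)H_0^2\le C(|T_{ii}|+|T_{jj}|)D_{00}$.
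\end{proof}

\begin{lemma}\label{sums}
At every Hermitian matrix $M$, we have $|\partial^kF|\le C$ for $k\le5$, and
\begin{gather}
\sum_{\nu:\,i=j}\pi_i|\partial^2F|+\sum_{\nu:\,i<j}\pi_i\pi_j|\partial^4F|\le Cd,\label{even}\\
\sum_{\nu:\,i<j}q_iq_j\,|\partial^3F-6g_ig_j\partial F|\le Cd^{1/4}.\label{odd}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $\Phi\le L$. Let $\vartheta$ be any nonnegative vector with $|\vartheta|_8\le C$. By H\"older's inequality, $\sum_{a,b}|T_{ab}|^{8-n}(\vartheta_a\vartheta_b)^n\le C$ for $n\le8$, and $\sum_a|T_{aa}|^{4-n}\vartheta_a^{2n}\le C$ for $n\le4$. So the partial derivatives of $\mathcal F$ of order $1\le r\le5$ satisfy
\begin{equation}\label{lattice}
\sum_{Y_1,\dots,Y_r}|\mathcal F_{Y_1\cdots Y_r}|\prod_{l=1}^r\vartheta_{a_l}\vartheta_{b_l}\le C,
\end{equation}
where $(a_l,b_l)$ is the label of $Y_l$.

By the chain rule, $\partial^kF$ is a finite sum of expressions $\sum\mathcal F_{Y_1\cdots Y_r}\prod_l\partial^{k_l}Y_l$ with $k_1+\dots+k_r=k$. Taking $\vartheta=H$ in \eqref{lattice} gives $|\partial^kF|\le C$.

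For the two sums take the vector $\vartheta$ of Lemma \ref{prof}. The coefficients $\mathcal F_{Y_1\cdots Y_r}$ do not depend on $\nu$. By \eqref{lattice} it is enough to fix $Y_1,\dots,Y_r$, divide by $\prod_l\vartheta_{a_l}\vartheta_{b_l}$, and sum over $\nu$. Let $U$ be the average of the $2r$ profiles $h_{a_l}/\vartheta_{a_l}$ and $h_{b_l}/\vartheta_{b_l}$. After the division, Lemma \ref{var} bounds a first derivative by $CU_iU_j$ and a higher one by $C(U_i+U_j)^2$.

In the second sum of \eqref{even}, this leaves monomials $U_i^nU_j^{n'}$ with $n,n'\le4$ and $n+n'\ge2$. In the first sum it leaves $U_i^2$ and $U_i^4$. Since $\sum_i\pi_iU_i^n\le Cd^{n/2}$ for $0\le n\le4$, we get \eqref{even}.

In \eqref{odd}, the terms with $r=3$ are bounded by $U_i^3U_j^3$ and contribute $O(d^{3/2})$. Up to exchanging $i$ and $j$, the terms with $r=2$ are bounded by $U_i^3U_j$, and those with $r=1$ by $|T_{ii}|U_iU_j+U_i^2h_i(j)$. Sum first over $j$, using the first condition in \eqref{profile} for $U$ and for $h_i/\vartheta_i$. What remains is at most
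\[
Cd^{-1/2}\sum_iq_i\big(U_i^3+|T_{ii}|U_i+\vartheta_iU_i^2\big)\le Cd^{-1/2}\sum_iq_i\big(U_i^3+|T_{ii}|^{3/2}+\vartheta_i^3\big).
\]
The vectors $(|T_{ii}|^{3/2})$ and $(\vartheta_i^3)$ are bounded in $\ell^{8/3}$. By \eqref{weights} and \eqref{profile}, the result is $O(d^{-1/2}d^{3/4})$.
\end{proof}

\subsection{The interpolation}

\begin{proof}[Proof of Proposition \ref{P3}]
Let $M_t$ be the matrix $A+W$ in which the $J\times J$ block of $W$ is replaced by that of
\[
\sqrt t\,W+\sqrt{1-t}\,\Gamma+(1-t^{3/2})\Sigma .
\]
Then $M_0=A+W^J$ and $M_1=A+W$.

The $J\times J$ block of $W$ is $\sum_\nu y_\nu V_\nu$. Here $y_\nu=\varsigma\re(\bar{\mathsf z}\xi_{ij})$, with $\varsigma=(\pi_i\pi_j)^{1/4}\in[N^{-1/2},d]$ and $\mathsf z=1$ on the diagonal. By (i) and \eqref{Sigma}, the block of $\Sigma$ is $\sum_{\nu:\,i<j}g_ig_j\E[y_\nu^3]V_\nu$. Let $v_\nu$ be the variance of the coordinate $\nu$ of $\Gamma$. Gaussian integration by parts gives
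\begin{equation}\label{ddt}
\frac d{dt}\E F(M_t)=\sum_\nu\Big(\frac{\E[y_\nu\partial F]}{2\sqrt t}-\frac{v_\nu}2\E\partial^2F\Big)-\frac{3\sqrt t}2\sum_{\nu:\,i<j}g_ig_j\E[y_\nu^3]\,\E\partial F .
\end{equation}
Condition on everything except $y=y_\nu$, and write $\partial F(M_t)=\phi(y)$. Then $\phi^{(k)}=t^{k/2}\partial^{k+1}F$, which is bounded for $k\le4$.

\emph{Off-diagonal coordinates.} Put $\mu_2=\E y^2=v_\nu$, $\mu_3=\E y^3$ and $\mu_4=\E[y^4;|y|\le1]$. We have $\E|y|^k\le C\varsigma^k$ for $k\le3$, and $\mu_4\le m_N\varsigma^4$. Taylor's formula gives
\[
\E[y\phi(y)]=\mu_2\phi'(0)+\tfrac12\mu_3\phi''(0)+\tfrac16\mu_4\phi'''(0)+O\big(\E\min(|y|^3,|y|^5)\big).
\]
It also gives $\E\phi'(y)=\phi'(0)+\frac12\mu_2\phi'''(0)+O(\varsigma^3)$, $\E\phi''(y)=\phi''(0)+O(\varsigma^2)$ and $\E\phi'''(y)=\phi'''(0)+O(\varsigma)$. Hence
\[
\E[y\phi]=\mu_2\E\phi'+\tfrac12\mu_3\E\phi''+\tfrac16(\mu_4-3\mu_2^2)\E\phi'''+O\big(\E\min(|y|^3,|y|^5)+m_N\varsigma^5\big).
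\]
In \eqref{ddt} the second order terms cancel. The third order term combines with the last sum to give $\frac14\sqrt t\,\mu_3\,\E[\partial^3F-6g_ig_j\partial F]$, and $|\mu_3|\le Cq_iq_j$. By Lemma \ref{sums}, the third and fourth order terms contribute $O(d^{1/4}+m_Nd)$ in total.

For the remainders, note that $\sum_\nu\varsigma^4\le C$ and $\sum_\nu\varsigma^5\le Cd$. Let $\Theta(s)$ be the supremum of $s'^4\,\Prob(|\xi_{ij}|>s')$ over $s'\ge s$, $N$ and $i<j$. Then
\[
\E\min(|y|^3,|y|^5)\le5\varsigma^4\int_0^\infty\min(1,s^{-2})\,\Theta(s/d)\,ds .
\]
By (iii) and dominated convergence, the integral tends to zero with $d$.

\emph{Diagonal coordinates.} Here $\E y^2$ and $v_\nu$ are at most $C\pi_i$, and
\[
\E[y\phi]=\E y^2\,\E\phi'+O\big(\pi_i\,\E[\xi_{ii}^2\min(1,d|\xi_{ii}|)]+\pi_id\big).
\]
By \eqref{even}, the second order terms contribute $O(d)$. By (iv), the sum of the remainders tends to zero with $d$.

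Altogether $|\frac d{dt}\E F(M_t)|\le Ct^{-1/2}(m_Nd+\epsilon(d))$, and we integrate over $[0,1]$.
\end{proof}

\section{Dependence on the deformation}\label{param}

This section proves Proposition \ref{P4}. For $\alpha\in(0,\infty)^N$ let $s_k=\sum_j\alpha_j^k$, and put
\[
\cM=\cM(\alpha)=\sqrt{Ns_2}\;\Gamma-s_2\diag(1/\alpha_j)-s_1 .
\]
If $A$ is diagonal and $R=\rho\diag(\alpha_j)$, then $s_3=1$, $s_2=N/\rho^2\ge1$, and $(A+\Gamma-E_A)/\eta=\cM(\alpha)$. Every $\alpha$ with $s_3=1$ arises in this way, from $A=-\sqrt{s_2/N}\diag(1/\alpha_j)$. By the invariance of $\Gamma$, it suffices to study
\[
\mathcal U(\alpha)=\E F(\cM(\alpha)),\qquad F=f(\Tr p_1(\cM),\dots,\Tr p_m(\cM)).
\]

\begin{lemma}\label{grad}
If $s_3=1$, then $\partial\,\mathcal U/\partial\alpha_j=c(\alpha)\alpha_j^2+O(\alpha_j^3)$. The number $c(\alpha)$ does not depend on $j$, and the implied constant depends only on $F$.
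\end{lemma}

\begin{proof}
\emph{Step 1: the loop equation.} Let $\cG=(\zeta-\cM)^{-1}$ and $Y(\zeta)=\Tr\cG-(s_1+\zeta)/s_2$. For $\zeta=\pm\ii$, Proposition \ref{P1} reads
\begin{equation}\label{mom}
\|Y(\zeta)\|_{L^p}\le C,\qquad \|\cG_{jj}\|_{L^p}\le C\alpha_j/s_2 .
\end{equation}
Call \emph{coefficient} any polynomial in $1/s_2$, in the derivatives of $f$, and in the quantities $Y(\pm\ii)$ and $\Tr\cG(\pm\ii)^k$ with $k\ge2$. By \eqref{ward} and \eqref{mom}, a fixed coefficient has moments bounded uniformly in $\alpha$.

Consider finite formal sums $\mathsf X=\sum\Psi\,p(\cM)$, with coefficients $\Psi$ and $p\in\cQ_1$. Define $[\mathsf X]_n$ by the expansion $\sum\Psi\,p(\lambda)=-\sum_{n\ge1}[\mathsf X]_n\lambda^{-n}$ at infinity. In particular $[\Psi\cG]_n=\Psi\zeta^{n-1}$. The gradient $\nabla\Psi$ of a coefficient is such a sum, with all $p$ in $\cQ_2$.

Start from $(\zeta+s_1+s_2/\alpha_j)\cG_{jj}=1+\sqrt{Ns_2}\,(\Gamma\cG)_{jj}$. Multiply by $\Psi$, take expectations and integrate by parts. For $\mathsf X=\Psi\cG$ this gives
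\begin{equation}\label{loop}
\E\mathsf X_{jj}=\frac{\alpha_j}{s_2}\,\E[\mathsf X]_1+\alpha_j\,\E(\cK\mathsf X)_{jj},
\end{equation}
where
\[
\cK(\Psi\cG)=\Psi Y(\zeta)\cG+\iota\Psi\cG^2+\tfrac2\beta(\nabla\Psi)\cG .
\]
From this formula and $\zeta\cG=1+\cM\cG$ we read off
\begin{equation}\label{coef}
\begin{aligned}
{}[\cK\mathsf X]_1&=\Tr\mathsf X-(s_1[\mathsf X]_1+[\mathsf X]_2)/s_2,\\
[\cK\mathsf X]_2&=\Tr\cM\mathsf X+(N-\iota)[\mathsf X]_1-(s_1[\mathsf X]_2+[\mathsf X]_3)/s_2 .
\end{aligned}
\end{equation}
The $\zeta$-derivatives of $(\zeta-\lambda)^{-1}$ at $\zeta=\pm\ii$ form a basis of $\cQ_1$. Differentiating in $\zeta$ with $\Psi$ fixed, we extend $\cK$ to a linear map from formal sums to formal sums. It does not depend on $j$, and \eqref{loop} and \eqref{coef} remain valid.

\emph{Step 2: iteration.} Take $\mathsf X=\nabla F$. As $p_l'\in\cQ_4$, we have $[\mathsf X]_1=[\mathsf X]_2=[\mathsf X]_3=0$. Four applications of \eqref{loop} give
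\[
\E\mathsf X_{jj}=\frac{c_2\alpha_j^2+c_3\alpha_j^3+c_4\alpha_j^4}{s_2}+\alpha_j^4\,\E(\cK^4\mathsf X)_{jj},\qquad c_n=\E[\cK^{n-1}\mathsf X]_1 .
\]
For $p\in\cQ_1$, \eqref{ward} gives $|p(\cM)_{jj}|\le C|\cG(\ii)_{jj}|$. So by \eqref{mom} the last term is $O(\alpha_j^5/s_2)$.

By \eqref{loop}, $\E\Tr\cK\mathsf X=\sum_k\E\mathsf X_{kk}/\alpha_k$. Hence \eqref{coef} yields
\[
c_2=\E\Tr\mathsf X,\qquad c_3=\sum_k\frac{\E\mathsf X_{kk}}{\alpha_k}-\frac1{s_2}\E\Tr\big((\cM+s_1)\mathsf X\big).
\]
On the other hand, the definition of $\cM$ gives
\[
\frac{\partial\cM}{\partial\alpha_j}=\frac{s_2}{\alpha_j^2}e_je_j^*-1-\alpha_j\Big(\diag(1/\alpha_k)-\frac{\cM+s_1}{s_2}\Big).
\]
Therefore $\partial\,\mathcal U/\partial\alpha_j=s_2\alpha_j^{-2}\,\E\mathsf X_{jj}-c_2-c_3\alpha_j=c_4\alpha_j^2+O(\alpha_j^3)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
When some coordinates of $\alpha$ tend to zero, the corresponding diagonal entries of $\cM$ tend to $-\infty$. By Schur's formula, $\cG(\pm\ii)$ tends to the resolvent of the remaining minor, completed by zeros. So $\mathcal U$ extends continuously, and zero coordinates can be deleted.

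Given $\alpha=\alpha(A)$ and $\alpha'=\alpha(A')$, join them by the path $\alpha_j(t)^3=(1-t)\alpha_j^3+t\alpha_j'^3$. Along it $s_3=1$, so $\sum_j\alpha_j^2\dot\alpha_j=0$. The leading term of Lemma \ref{grad} drops out, and
\[
|\mathcal U(\alpha)-\mathcal U(\alpha')|\le C\sum_j\max(\alpha_j,\alpha_j')\,|\alpha_j^3-\alpha_j'^3|\le6C\,|\alpha-\alpha'|_\infty .\qedhere
\]
\end{proof}

\section{The case of bounded rank}\label{finite}

\begin{proof}[Proof of Corollary \ref{bbp}]
(a) For Gaussian noise the statement is \cite[Theorem 1.2]{BV}: the variables $N^{2/3}(\lambda_k(A+\Gamma)-2)$ converge jointly to the negatives of the eigenvalues of the multivariate stochastic Airy operator with boundary parameters $w_j$.

Let $N\ge2r$ and $\ell=\omega-\lambda_1(A)$. The zero eigenvalues of $A$ give $\omega^{-2}\le2$. If $\lambda_1(A)>0$, then
\[
\ell^{-2}\le N-(N-r)\omega^{-2}\le2r+2N(\omega-1)\le2N\ell+CN^{2/3}.
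\]
In all cases $\ell\ge cN^{-1/3}$, and so $\rho^3\le r\ell^{-3}+3N\le CN$. Thus $\eta\asymp N^{-2/3}$ and $\delta\le\sqrt N\eta\le CN^{-1/6}$.

Comparing Proposition \ref{P1} with the Gaussian limit shows that $E_A=2+O(N^{-2/3})$. Since $m_N=o(\log N)$, Theorem \ref{main} applies, without $\Sigma$.

(b) Now $R$ commutes with all permutations. So $|Re_i|=1$, $\delta=N^{-1/6}$ and $R_{ii}=\av R$, and Theorem \ref{main} applies.

Let $A'=A+B$ with $\|B\|_2=O(N^{-1/2})$, and use primes for the quantities attached to $A'$. Its top eigenvalue is $\theta'=\theta+N^{-1}\sum_{i,j}B_{ij}+O(1/N)$. By the Hoffman--Wielandt inequality, the squares of its other eigenvalues sum to $O(1/N)$, so their moduli sum to $O(1)$.

Put $\ell=\omega'-\theta'$ and $s=\sqrt{1-\theta^{-2}}$. The equation for $\omega'$ reads $1/(N\ell^2)=1-\omega'^{-2}+O(1/N)$. Hence $\ell\sim1/(s\sqrt N)$, $\eta'\sim s/\sqrt N$ and $\alpha(A')\to(1,0,\dots)$. Moreover
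\[
E_{A'}=\omega'+\frac1{N\ell}+\frac1{\omega'}+O\Big(\frac1N\Big)=\theta'+\frac1{\theta'}+\frac{2s+o(1)}{\sqrt N}.
\]
The case $N=1$ of Theorem \ref{class} shows that $\mu_{(1,0,\dots)}=\mathcal N(-2,2/\beta)$. So $\sqrt N(\lambda_1(A'+\Gamma)-\theta'-1/\theta')$ converges to $\mathcal N(0,2s^2/\beta)$.

Taking $B=0$ gives $\av R\to1/\theta$. Taking $B=\Sigma$ then gives $\theta'=\theta+(\kappa_N\theta^{-2}+o(1))N^{-1/2}$, and the claim follows.
\end{proof}

\section{The case where universality fails}\label{fail}

\subsection{Necessity of the hypotheses}

\begin{proof}[Proof of Theorem \ref{nec}]
(a) By \eqref{basic}, along a subsequence some index $i$ has $|Re_i|\ge c\sqrt N$. Then $\rho\ge c\sqrt N$ and $R_{ii}\ge|Re_i|^2/\|R\|\ge c^2\sqrt N$.

Let $K\ge1$, $x=K/\sqrt N$, $L=(1+K)/c^2$ and $A'=A+LN^{-1/2}e_ie_i^*$. Since $(R_x)_{ii}\ge R_{ii}/(1+K)\ge\sqrt N/L$, we have $\lambda_1(A')\ge\omega+x$. As $A'\ge A$ and $E_x$ increases with $x$, \eqref{Ex} gives
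\[
E_{A'}\ge E_x\ge E_A+\frac{c^3K}{2\sqrt N}.
\]
Put $t=E_A+c^3K/(4\sqrt N)$. Both $\eta_A$ and $\eta_{A'}$ are at most $N^{-1/2}$. So for $K$ large, Proposition \ref{P1} gives
\[
\Prob(\lambda_1(A+\Gamma)>t)\le0.01,\qquad \Prob(\lambda_1(A'+\Gamma)>t)\ge0.99 .
\]
Take $W$ distributed as $\Gamma+LN^{-1/2}\diag(n_j)$, with independent standard Gaussian variables $n_j$. For this matrix $\Sigma=0$. On the event $n_i\ge1$, whose probability exceeds $0.15$, we have $A+W\ge A'+\Gamma+D$. Here $D$ is the diagonal matrix formed by the other $n_j$; it is independent of $\Gamma$ and $n_i$, and has the law of $-D$. As $\lambda_1$ is convex, adding one of $\pm D$ does not decrease it. Hence $\Prob(\lambda_1(A+W)>t)\ge0.15\cdot0.99/2>0.07$.

(b) Choose $s_n\to\infty$ with $s_n^4\,\Prob(|\xi_{12}|>s_n)\ge c$. Fix $L$, and let $N=\lfloor s_n^2/L^2\rfloor$. With probability bounded away from zero, some off-diagonal entry has $|W_{ij}|>L$. By (iv), $\max_i|W_{ii}|\to0$ in probability. A test vector supported on $\{i,j\}$ then gives $\lambda_1(A+W)\ge L-\|A\|-o(1)$. On the other hand $E_A\le\|A\|+2$ and $\eta\to0$. It remains to take $L$ large.

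(c) By (b) we may assume (iii). Let $A^{(k)}=2\sum_{i\le k}e_ie_i^*$. We first show that, for each fixed $L$ and $t=5/2+LN^{-1/2}$,
\begin{equation}\label{heavy}
\liminf_N\Prob\big(\lambda_1(A^{(1)}+W)\ge t\big)\ge1/2 .
\end{equation}
Let $h$ be the first column of $W$ without its diagonal entry, and let $W'$ be the complementary minor. The variable $|\xi_{12}|^2$ has infinite variance and tail $o(s^{-2})$. It therefore lies in the domain of attraction of the normal law, with norming constants much larger than $\sqrt N$ \cite[XVII.5]{Fe}. So for some $L_N\to\infty$ we have $\Prob(|h|^2\ge1+L_NN^{-1/2})\to1/2$. Moreover $|h|\to1$ in probability, and $|h|_\infty\le N^{-1/4}$ with probability tending to one.

By Schur's formula, $\lambda_1(A^{(1)}+W)<t$ implies $\lambda_1(A'+W')<t$, where $A'=hh^*/(t-2-W_{11})$. On an event of probability $1/2-o(1)$ determined by the first column, the nonzero eigenvalue $\theta'$ of $A'$ satisfies $\theta'\to2$ and $\sqrt N(\theta'-2)\to\infty$. On this event $A'$ has $\delta\le CN^{-1/12}$ and $E_{A'}\ge\theta'+1/\theta'$.

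Apply Theorem \ref{main} conditionally on the first column. The normalization of $W'$ causes only an error $O(1/N)$. We obtain $\lambda_1(A'+W')\ge\theta'+1/\theta'-O_{\Prob}(N^{-1/2})$, which proves \eqref{heavy}.

Since $A^{(k)}\ge A^{(1)}$, there is a sequence $k=k_N\to\infty$ along which $\lambda_1(A^{(k)}+W)\ge5/2+3\sqrt{k/N}$ with probability at least $1/3$. Now $E_A$ is the minimum of $y+\av{(y-A)^{-1}}$ over $y>\lambda_1(A)$. Taking $y=2+\sqrt{k/N}$ gives $E_{A^{(k)}}\le5/2+2\sqrt{k/N}$. As $\eta\le N^{-1/2}$, tightness fails, although $\alpha_1(A^{(k)})\le k^{-1/3}\to0$.
\end{proof}

\subsection{Localized deformations}

\begin{proof}[Proof of Theorem \ref{loc}]
For $x=0$ and the set $J$ of the theorem, $\delta_J^3\le2\max_{i\in J}\sigma_i/\sqrt N\to0$. It is therefore enough to show that $\Phi(A+W)$, with $x=0$, and $(\lambda_1(A+W)-E_A)/\eta$ are tight. Proposition \ref{P3} and \eqref{sand} then conclude as in Section \ref{core}.

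If $\delta\to0$, tightness was proved in Section \ref{core}. Passing to a subsequence, we may thus assume that $|Re_i|\ge c\sqrt N$ for some $i=i_N$. In particular $\rho\ge c\sqrt N$.

Take $x=K/\rho$ and the full set of indices. Mark the quantities defined from these data by $\sharp$. Since $\|R_x\|\le\sqrt N/K$, we have $(\delta^\sharp)^3\le N^{-1/2}+1/K$. For $M=A+\Sigma^\sharp+\Gamma$, Lemma \ref{barrier} gives, with constants independent of $K$,
\[
\E[1_\Omega\Phi^\sharp]\le C,\qquad \E[1_\Omega\Phi_1^\sharp]\le C\sum_a(\sigma_a^\sharp/\rho)^4\le C(\delta^\sharp/c)^4,\qquad \E[1_\Omega(\lambda_1-E_x)_+]\le C\eta .
\]
The constant in Proposition \ref{P3} does not depend on $K$ either. So, given $\epsilon>0$, we can choose first $L$ and then $K$ such that, for large $N$ and with probability at least $1-\epsilon$, the matrix $M=A+W$ satisfies
\[
\Phi^\sharp\le L,\qquad \Phi_1^\sharp\le(c/4)^4,\qquad \lambda_1(M)\le E_x+L\eta .
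\]

We work on this event. By \eqref{ward}--\eqref{Ex} and $\sigma^\sharp\le\sigma$,
\[
|T_{ab}|\le|T_{ab}^\sharp|+2K^4|T^\sharp_{aa}|^{1/2}|T^\sharp_{bb}|^{1/2}+K\sqrt{\sigma_a\sigma_b}/\rho,\qquad \Phi_0\le C(K)\Phi_0^\sharp .
\]
Hence $\Phi\le C(K,L)$. Also $\lambda_1(M)\le E_A+(K^2+L)\eta$.

For the lower bound, note that $\sigma_i^\sharp=|R_xe_i|\ge c\sqrt N/(2K)$ for large $N$. So $(R_x)_{ii}\ge(\sigma_i^\sharp)^2/\|R_x\|\ge c\sigma_i^\sharp/2$. Since $|T_{ii}^\sharp|\le c/4$, we get
\[
\|G(E_x+\ii\eta)\|\ge|G(E_x+\ii\eta)_{ii}|\ge c^2\sqrt N/(8K).
\]
Some eigenvalue therefore lies within $8K\eta/c^3$ of $E_x\ge E_A$. This completes the proof of tightness.
\end{proof}

\end{document}
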